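\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title{The complete arctic curve of the 20V model on a triangle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the arctic curve of the Twenty Vertex model on a triangle with domain wall boundary conditions, for all integrable weights of the disordered phase. It has six explicit branches, one for each frozen phase. We prove the three outer branches predicted by Di Francesco, and we find and prove the three inner ones, for which there was no prediction away from the free fermion point. The proof carries an auxiliary line across the lattice by random Yang--Baxter moves. It also establishes the Colomo--Pronko arctic curve of the Six Vertex model in the whole range $-1<\Delta<1$.
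\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Ice-type lattice models remember their boundary conditions at large scale. The standard example is the Six Vertex (6V) model with domain wall boundary conditions (DWBC) \cite{Kor,Ize}. Its typical configurations are frozen near the corners of the domain, up to a deterministic interface called the arctic curve. For free fermions this phenomenon is well understood, from the arctic circle theorem \cite{JPS} to the theory of dimer limit shapes \cite{KO}.

Much less is known in the presence of interaction. Colomo and Pronko \cite{CP} predicted the arctic curve of the 6V-DWBC model in the disordered phase $-1<\Delta<1$, where $\Delta=(a^2+b^2-c^2)/(2ab)$, and Colomo and Sportiello \cite{CS} rederived it by their heuristic Tangent Method. Aggarwal \cite{Agg} proved the prediction for $a=b=c$. Very recently Liao and Zhang \cite{LZ} proved it, together with Airy fluctuations, when $c\geq\max(a,b)$. This condition makes the model stochastically monotone and forces $\Delta\leq\frac12$. Bufetov \cite{Buf} has announced the full limit shape for $\Delta<-1$ and for $-1<\Delta\leq\frac12$. To our knowledge the range $\frac12<\Delta<1$ has remained open.

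The ice model of the triangular lattice is the Twenty Vertex (20V) model \cite{Kel}. Its domain wall versions were introduced in \cite{DG}, and the Tangent Method was applied to them in \cite{DDG}. The uniform 20V model is tied to the 6V weights $(1,\sqrt2,1)$, for which $\Delta=1/\sqrt2$ lies in the range just mentioned. In \cite{DF}, Di Francesco studied the 20V model on a triangle and predicted three outer branches of its arctic curve. He also argued that three more frozen phases meet at the midpoint of the hypotenuse. The inner branches bounding them were out of reach of the method, except by analytic continuation at the free fermion point.

Here we obtain all six branches, with proofs, for all weights of the disordered phase. Our main result is Theorem \ref{main}. The branches form a closed curve, each of them is traced by the boundary of a frozen domain, and the six domains fill the exterior of the curve, up to two segments. The outer branches are those predicted in \cite{DF}. The same proof gives the Colomo--Pronko curve for all $-1<\Delta<1$ (Theorem \ref{sixv}).

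We place an extra line on one side of the domain, where it is frozen, and carry it to the other side by random Yang--Baxter moves. In each frozen domain it creates one path, which behaves at large scale as a random walk reflected off the boundary of that domain. The endpoint of this path can be located from an exact formula, and it determines a tangent to the arctic curve. Random Yang--Baxter moves are a known tool \cite{GM,BP}. They were used to follow extremal points of clusters in \cite{DKKMO}, and for 20V enumeration in \cite{Yos}. The work closest to ours is \cite{LZ}, where the outermost 6V path is probed by an independent random walk. The partition function \eqref{IK} appears there too, and is also estimated by comparison with an explicit orthogonality weight. Producing the walk by Yang--Baxter moves removes the condition $c\geq\max(a,b)$. It also lets us treat domains enclosed between two paths, as the inner branches require.

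Section \ref{defsec} sets up the model and its transformations. In Section \ref{enumsec} we add the auxiliary line, relate the result to the 6V model, and locate the points where the line reverses its arrow. Section \ref{arcticsec} contains the random walk argument and the main theorems. Section \ref{exsec} treats the uniform and free fermion cases, and Section \ref{discsec} lists some remaining questions.

\section{Definition of the model}\label{defsec}

\subsection{Integrable weights}

Fix $0<\ga<\pi$, and put $\al=\pi/\ga$ and
$$a(u)=\sin(\ga-u),\quad b(u)=\sin u,\quad c=\sin\ga,\quad
\phi(u)=\frac{c}{a(u)b(u)}=\cot u+\cot(\ga-u).$$
Note that $\phi=(\log(b/a))'$ and that $(\log\phi)''>0$ on $(0,\ga)$.

Consider an arrangement of oriented curves in a disc, called lines, each carrying a rapidity. A configuration puts an arrow on every edge, with two incoming arrows at every crossing (the ice rule). An edge has sign $+$ if its arrow follows the orientation of its line, and sign $-$ otherwise. If $\ell'$ crosses $\ell$ from the left of $\ell$ to its right, the \emph{angle} $u$ of the crossing is the rapidity of $\ell'$ minus that of $\ell$. The crossing has weight $a(u)$ if its four signs are equal, $b(u)$ if one line carries $++$ and the other $--$, and $c$ otherwise. Weights are unchanged if we reverse all arrows, or if we reverse the orientation of one of the two lines and replace $u$ by $\ga-u$.

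We use the Yang--Baxter equation in the following form \cite{Bax}. Suppose three lines bound a triangular face which is not cyclically oriented. Moving one line across the crossing of the other two preserves the total weight of the three crossings, summed over the three inner arrows, for every choice of the six outer arrows. Consequently, if two lines cross at most once and no three form a cyclic triangle, the partition function depends only on the rapidities, the cyclic order of the ends and the external arrows. All arrangements below are of this kind.

Draw the triangular lattice on $\Z^2$. Give its rows, diagonals and columns the \emph{standard orientations} $(1,0)$, $(1,-1)$, $(0,-1)$ and the rapidities $0,\delta,\theta$, where
\begin{equation}\label{range}
0<\delta<\theta<\ga<\pi .
\end{equation}
Shifting the diagonals up by $\frac12$ turns each vertex into a small triangle of a Kagome lattice. Summing over the arrows of that triangle gives the integrable 20V weights \cite{Kel,DF}, so we may work on the Kagome lattice throughout. The parameters $\eta,\lambda,\mu$ of \cite{DF} are related to ours by
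$$\ga=\pi-2\eta,\qquad \theta=\lambda-\eta,\qquad \delta=\tfrac12(\lambda-\eta-\mu),$$
and \eqref{range} is exactly the disordered phase considered there.

\subsection{The model on the triangle}\label{trisec}

The triangle $\cT_m$ consists of the vertices $(-j,i)$ with $0\leq j\leq i<m$. Its external edges form four \emph{blocks}. The $2m$ edges of the top side (block N) point out, and the $2m$ edges of the right side (block E) point in. Along the hypotenuse, the upper $m$ edges (block W) point in and the lower $m$ edges (block S) point out. We give each configuration a probability proportional to its weight. This is the 20V$_3$ model of \cite{DF}.

Let $n=\lceil m/2\rceil$. The top $n$ rows join W to E, and the rightmost $n$ columns join N to S. We call these the \emph{main} lines. The $m$ diagonals, the other $m-n$ rows and the other $m-n$ columns join adjacent blocks, and we call them \emph{spectators}.

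We rescale by $1/n$ and put the origin $O$ at the midpoint of the hypotenuse, so that $\cT_m$ tends to
$$\cT=\{(x,y):\ x\leq1,\ y\leq1,\ x+y\geq0\}.$$
The six frozen phases $F_j$ are numbered as in \cite{DF}. The table gives the signs of the rows, diagonals and columns in each phase, and a point $O_j$ where two blocks meet.
$$\begin{array}{c|cccccc}
j&0&1&2&3&4&5\\ \hline
F_j&{-}{-}{-}&{+}{-}{-}&{-}{-}{+}&{+}{+}{-}&{-}{+}{+}&{+}{+}{+}\\
O_j&(1,1)&(-1,1)&(1,-1)&O&O&O
\end{array}$$
The edges whose arrows differ from those of $F_j$ form directed paths, which may touch but do not cross. These paths cut the domain into regions. The \emph{facet} $\cC_j$ is the region containing the boundary face at $O_j$, and its \emph{walls} are the paths that bound it. All edges inside $\cC_j$ agree with $F_j$.

The boundary conditions determine the ends of the walls. The facets $\cC_0,\cC_1,\cC_2$ have one wall each, and contain the boundary faces along the two blocks that meet at $O_j$. The facet $\cC_3$ contains the boundary faces along W, and its two walls join $O_1$ and $O$ to two adjacent edges of E. The facet $\cC_4$ is its mirror analogue. The facet $\cC_5$ has three walls, which run from N to E, from N to $O$, and from $O$ to E. Since the paths are directed, each facet is the region between two uniformly Lipschitz graphs in suitable linear coordinates.

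\subsection{Transformations of the model}

The \emph{mirror symmetry} $(x,y)\mapsto(y,x)$, followed by the reversal of all arrows, maps the model to itself with $\delta$ replaced by $\theta-\delta$. It exchanges $F_1$ with $F_2$ and $F_3$ with $F_4$, and it fixes $F_0$ and $F_5$.

The next lemma is the unravelling argument of \cite{DG,DF}, in a form that allows additional lines.

\begin{lemma}\label{unravel}
Suppose the external edges of an arrangement form four consecutive blocks N, E, S, W, pointing out, in, out, in. Suppose its lines are $k$ disjoint main rows, $k$ disjoint main columns, and any number of spectators. Its partition function is then the 6V-DWBC partition function of the main lines, times one factor for each crossing that involves a spectator. This factor is the weight of the crossing when both lines keep the signs they have in a block they share.
\end{lemma}

\begin{proof}
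If two lines ending in the same block cross, then so do two lines with adjacent ends in that block. Move their crossing next to the boundary. Its two external arrows both point in or both point out, so the ice rule fixes the other two arrows. We may therefore delete the crossing at the cost of the stated factor. A spectator shares a block with every line it crosses, so repeating this step disconnects all spectators.
\end{proof}

The \emph{reduced model} is obtained from $\cT_m$ by erasing the $m-n$ spectator rows.

\begin{lemma}\label{reduced}
The arrows around the vertices of the top $n$ rows have the same joint law in the original and in the reduced model.
\end{lemma}

\begin{proof}
Fix these arrows and consider the rest of the lattice. There the spectator rows cross only columns, which end in S, and diagonals, which end in E. Apply the preceding proof to the blocks S and E. It removes the spectator rows at the cost of a factor that does not depend on the fixed arrows.
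\end{proof}

\section{Enumerative results}\label{enumsec}

\subsection{An auxiliary line}\label{probesec}

We add a line, the \emph{probe}, which depends on a parameter $s$. We do so in two settings. In both, the lattice is extended and oriented so that it can be redrawn as a diagram $\cG$ whose lines run from inputs on the left to outputs on the right. The probe runs from the top of $\cG$ to its bottom, and crosses each line $\ell$ once, at an angle $u_\ell\in(0,\ga)$.

\smallskip\noindent
\emph{Sweep 1: $\delta<s<\theta$.} Take the original model, and prolong the diagonals and columns beyond N until every diagonal has crossed every column. Orient all lines like the arrows of $F_2$. Give the rows, diagonals, columns and probe the rapidities $\ga$, $\ga+\delta$, $\theta$ and $\ga+s$. The angles $u_\ell$ are then $s$, $s-\delta$ and $\ga+s-\theta$. The probe starts at $O_2$. In order from there, the inputs are E and the tops of the columns. The outputs are S, W and the upper ends of the diagonals.

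\smallskip\noindent
\emph{Sweep 2: $\theta<s<\ga$.} Take the reduced model, and prolong the main rows and the spectator columns beyond W until each of the former has crossed each of the latter. Keep the standard orientations and give the probe rapidity $s$. The angles are $s$, $s-\delta$ and $s-\theta$. The probe starts at $O_0$. The inputs are N and the left ends of the rows. The outputs are E, S and the bottoms of the spectator columns. When working in $\cG$ we reverse all arrows, so that $+$ means agreement with $F_0$.

\smallskip
In both cases the ice rule freezes the crossings of the prolonged lines. From top to bottom, the inputs form two groups with signs $+,-$, and the outputs form three groups with signs $+,-,+$. We give both ends of the probe the sign $+$.

In its \emph{initial position} the probe crosses the input edges. The ice rule, applied from both ends, forces all its edges to be $+$. Thus the probe does not affect the law of the other arrows.

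In its \emph{final position} the probe crosses the output edges. Its crossings with the third group are frozen in the same way. Along the first group its sign can only change from $+$ to $-$, and along the second only from $-$ to $+$. So it changes sign once along each of these groups, or not at all. Let $Y^{\rm out}_n$ and $Y^{\rm in}_n$ be the rescaled positions of the first and second changes. If there are none, let both be the point where the two groups meet.

\subsection{Relation to the 6V model}

Put the probe in its final position, discard the frozen part just described, and return to the standard orientations and the original arrows. Cut the probe where the first two groups meet, and let the two loose ends cross once. The two halves become a new main column, with both ends pointing out, and a new main row, with both ends pointing in. The new row runs along S. The new column runs along W in Sweep 1 and along E in Sweep 2. By the ice rule at the extra crossing, the configurations before and after the cut are in bijection.

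We may now vary the rapidities of the two halves separately. Let $\si$ be the angle of the new column with the old main rows, and $\si'$ the angle of the new row with the old main columns. The uncut probe corresponds to
\begin{equation}\label{base}
(\si_0,\si_0')=(s,\theta-s)\ \text{ in Sweep 1},\qquad (\si_0,\si_0')=(s,\theta+\ga-s)\ \text{ in Sweep 2}.
\end{equation}
The extra crossing has angle $v=\si+\si'-\theta$. Its weight is $a(v)$ or $c$ in Sweep 1, and $b(v)$ or $c$ in Sweep 2. At \eqref{base} this weight always equals $c$. By Lemma \ref{unravel}, the partition function after the cut is, up to a factor independent of $\si$ and $\si'$,
\begin{equation}\label{cut}
\begin{cases}
\big(a(\theta-\si)\,a(\theta-\si')\big)^{m-n}\,Z_{n+1}[\si,\si']&\text{in Sweep 1},\\
a(\si-\delta)^{m}\,Z_{n+1}[\si,\si']&\text{in Sweep 2}.
\end{cases}
\end{equation}
Here $Z_{n+1}[\si,\si']$ is the 6V-DWBC partition function with row rapidities $0,\dots,0,\theta-\si'$ and column rapidities $\theta,\dots,\theta,\si$.

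For row rapidities $x_i$ and column rapidities $y_j$, Izergin's formula \cite{Ize} gives the 6V-DWBC partition function as
$$\frac{\prod_{i,j}a(y_j-x_i)b(y_j-x_i)}{\prod_{i<j}\sin(x_i-x_j)\sin(y_j-y_i)}\ \det\big(\phi(y_j-x_i)\big).$$
As in \cite{ZJ}, for $0<\operatorname{Re}u<\ga$ we write
$$\phi(u)=\int_\R e^{(u-\theta)x}\,d\nu(x),\qquad
d\nu=e^{(\theta-\ga/2)x}\,\frac{\sinh((\pi-\ga)x/2)}{\sinh(\pi x/2)}\,dx .$$
Let $P_k$ be the orthonormal polynomials of $\nu$, and let $p_k(\si)=\int P_k(x)e^{(\si-\theta)x}d\nu$. In the confluent limit the determinant becomes a bordered moment determinant of $\nu$. Let $Z_n$ be the homogeneous partition function with angle $\theta$. Taking the Schur complement of the moment block gives
\begin{equation}\label{IK}
\begin{gathered}
\frac{Z_{n+1}[\si,\si']}{Z_n}=\left(\frac{a(\si)b(\si)\,a(\si')b(\si')}{\sin(\si-\theta)\sin(\si'-\theta)}\right)^{n}R_n,\\
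R_n=c-a(v)b(v)\sum_{k<n}p_k(\si)p_k(\si').
\end{gathered}
\end{equation}
This holds near $(\theta,\theta)$, and hence for all $\si,\si'\in(0,\ga)$ by analyticity.

\subsection{Asymptotics of the 6V partition function}

The function $\chi(u)=\cot u-\al\cot\al u$ is odd and analytic on $(-\ga,\ga)$. It is increasing, because $\sin\al u<\al\sin u$ for $0<u<\ga$. Also $\phi(u)=\chi(u)+\chi(\ga-u)$. For $0<s<\ga$ set
\begin{equation}\label{fdef}
f(s)=\chi(\ga-s)+\chi(s-\theta)>0,\qquad \rho(s)=\frac{\sin\al(s-\theta)}{\sin\al s},
\end{equation}
and
$$G(s)=\log\frac{a(s)b(s)\rho(s)}{\sin(s-\theta)},\qquad\text{so that}\qquad G'(s)=\cot s-f(s).$$
The exponent $G$ is the one found in \cite{CP}; see \cite{GL,LZ} for related rigorous asymptotics. We need only an upper bound, which has a short proof for every $\ga$.

\begin{lemma}\label{upper}
With $(\si_0,\si_0')$ as in \eqref{base} and $\si$ real and close to $\si_0$,
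$$\limsup_{n\to\infty}\frac1n\log\left|\frac{Z_{n+1}[\si,\si_0']}{Z_{n+1}[\si_0,\si_0']}\right|\leq G(\si)-G(\si_0).$$
The same holds with the roles of the two variables exchanged.
\end{lemma}

\begin{proof}
The function $\rho$ is an increasing bijection from $(0,\ga)$ to $\R$, and
\begin{equation}\label{rho}
1-\rho(\si)\rho(\si')=\frac{\sin\al\theta\,\sin\al(\si+\si'-\theta)}{\sin\al\si\,\sin\al\si'} .
\end{equation}
In particular, if $\si,\si'\in(0,\ga)$ and $|\rho(\si)\rho(\si')|<1$, then $0<\si+\si'-\theta<\ga$.

We claim that for every $\si_1\in(0,\ga)$ and $\eps>0$,
\begin{equation}\label{pk}
|p_k(\si)|\leq C\,(|\rho(\si_1)|+\eps)^k
\end{equation}
for all $k$ and all $\si$ in a complex neighborhood of $\si_1$.

To see this, compare $\nu$ with $d\nu_0=e^{\theta x}(1+e^{\ga x})^{-1}dx$, for which $\int e^{(u-\theta)x}d\nu_0=\al/\sin\al u$. The density $d\nu/d\nu_0$ is positive, continuous and tends to $1$ at $\pm\infty$, so the two $L^2$ norms are equivalent. Since $\rho(\zeta)$ is a M\"obius function of $e^{2i\al\zeta}$, it maps the strip $\theta<2\operatorname{Re}\zeta<\ga+\theta$ conformally onto the unit disc. The formula $|\sin(x+iy)|^2=\sin^2x+\sinh^2y$ shows that $|\rho(\operatorname{Re}\zeta)|\leq|\rho(\zeta)|$ in this strip. For $\zeta$ in the strip put
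$$E_\zeta(x)=(\al\sin\al\theta)^{-1/2}\sin(\al\zeta)\,e^{(\zeta-\theta)x}.$$
By \eqref{rho}, $\int E_\zeta E_{\zeta'}\,d\nu_0=(1-\rho(\zeta)\rho(\zeta'))^{-1}$. Hence $E_\zeta=\sum_jQ_j\,\rho(\zeta)^j$, where the $Q_j$ are real polynomials of degree $j$, orthonormal for $\nu_0$. (They are Meixner--Pollaczek polynomials.)

If $|\rho(\si_1)|<1$, then \eqref{pk} follows from the Cauchy--Schwarz inequality, since $P_k$ is $\nu$-orthogonal to the terms $j<k$ of $E_\si$. If $|\rho(\si_1)|\geq1$, consider $\int E_\zeta\,e^{(\si-\theta)x}d\nu$, which is a constant multiple of $\sin(\al\zeta)\phi(\zeta+\si-\theta)$. By the remark after \eqref{rho}, this is a bounded holomorphic function of $r=\rho(\zeta)$ on $|r|\leq(|\rho(\si_1)|+\eps)^{-1}$, uniformly for $\si$ near $\si_1$. Cauchy's estimates give
$$\Big|\int Q_j\,e^{(\si-\theta)x}d\nu\Big|\leq C(|\rho(\si_1)|+\eps)^j.$$
The coefficients of $P_k$ in the basis $Q_0,\dots,Q_k$ are bounded uniformly in $k$, so summing over $j\leq k$ proves \eqref{pk}.

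Parseval's identity $\phi(v)=\sum_kp_k(\si)p_k(\si')$ holds near $(\theta,\theta)$, where both exponentials are $L^2$ limits of polynomials. By \eqref{pk} it extends analytically to the connected set of real pairs with $|\rho(\si)\rho(\si')|<1$. On that set $R_n=a(v)b(v)\sum_{k\geq n}p_k(\si)p_k(\si')$. Apply \eqref{pk} to this expression on that set, and to the finite sum in \eqref{IK} elsewhere. We obtain, for all $\si,\si'\in(0,\ga)$,
$$\limsup_{n\to\infty}|R_n|^{1/n}\leq|\rho(\si)\rho(\si')|.$$
At \eqref{base} we have $v\in\{0,\ga\}$, so $R_n=c$ and $\rho(\si_0)\rho(\si_0')=1$. The lemma now follows from \eqref{IK}.
\end{proof}

\subsection{Location of the sign changes}

Let $\psi$ be the odd function equal to $\phi$ on $(0,\ga)$, and define
\begin{equation}\label{Ldef}
\begin{aligned}
\cL_s(x,y)&=y\,\psi(s)+(x+y)\,\psi(s-\delta)+x\,\psi(s-\theta),\\
g(s)&=\psi(s)+\psi(s-\theta)-f(s).
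\end{aligned}
\end{equation}
For the reduced model, let $\cL_s^+$ be $\cL_s$ with its first term replaced by $\max(y,0)\,\psi(s)$. From \eqref{fdef} we get
\begin{equation}\label{fg}
\begin{aligned}
&g(s)=-f(\theta-s)&&\text{for }s<\theta,\\
&g(s)=\chi(s)+\chi(\theta+\ga-s)>0,\quad f(s)=f(\theta+\ga-s)&&\text{for }s>\theta.
\end{aligned}
\end{equation}

\begin{thm}\label{flips}
In Sweep 1, $\cL_s(Y^{\rm out}_n)\to g(s)$ and $\cL_s(Y^{\rm in}_n)\to f(s)$ in probability. In Sweep 2 the same holds with $\cL^+_s$ in place of $\cL_s$.
\end{thm}

\begin{proof}
For a given configuration, let $\Pi(\si)$ be the product of the weights along the new column, leaving out the extra crossing. Divide it by $a(\theta-\si)^{m-n}$ in Sweep 1 and by $a(\si-\delta)^m$ in Sweep 2, and call the result $\tilde\Pi(\si)$. By \eqref{cut} and Lemma \ref{upper}, for $\si$ near $s$,
$$\mathbb E\big[\tilde\Pi(\si)/\tilde\Pi(s)\big]\leq e^{n(G(\si)-G(s))+o(n)} .$$
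The second derivative of $\log\tilde\Pi$ near $s$ is $O(n)$, uniformly in the configuration. Markov's inequality, with $\si-s$ small and of either sign, therefore gives
\begin{equation}\label{lln}
n^{-1}(\log\tilde\Pi)'(s)\longrightarrow G'(s)=\cot s-f(s)\quad\text{in probability}.
\end{equation}
The same argument applies to the new row, at $\si_0'$.

In Sweep 1, write $Y^{\rm in}_n=(-y,y)$, up to $O(1/n)$. The weights along the new column are $a(\si)$ and $b(\theta-\si)$ between $O$ and this point, and $b(\si)$ and $a(\theta-\si)$ beyond it. So \eqref{lln} reads $y\,(\phi(s)+\phi(\theta-s))\to f(s)$. With $Y^{\rm out}_n=(x,-x)$, the new row likewise gives $x\,(\phi(\theta-s)+\phi(s))\to f(\theta-s)$.

In Sweep 2, write $Y^{\rm out}_n=(1,y)$. The weights along the new column are $a(\si)$ and $a(\si-\delta)$ above this point, and $b(\si)$ and $b(\si-\delta)$ below it. Hence
$$\max(y,0)\,\phi(s)+(1+y)\,\phi(s-\delta)\to\phi(s)-f(s).$$
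With $Y^{\rm in}_n=(x,-x)$, the weights along the new row are $a(\si')$ between $O$ and this point, and $b(\si')$ beyond it. Hence $x\,\phi(\si_0')\to f(\si_0')$, where $\phi(\si_0')=\phi(s-\theta)$.

By \eqref{Ldef} and \eqref{fg}, these four limits are the ones claimed.
\end{proof}

\section{Asymptotic results: the arctic curve}\label{arcticsec}

\subsection{The six branches}

The branch $\Gamma_j$ is the envelope of the lines $\cL_s=h(s)$, where the function $h$ and the range of $s$ are given by the following table.
\begin{equation}\label{branches}
\begin{array}{c|ccc}
&0<s<\delta&\delta<s<\theta&\theta<s<\ga\\ \hline
h=f&\Gamma_1&\Gamma_3&\Gamma_5\\
h=g&\Gamma_4&\Gamma_2&\Gamma_0
\end{array}
\end{equation}
That is, $\Gamma_j$ is the closure of the curve $s\mapsto X_j(s)$ defined by the linear system
\begin{equation}\label{env}
\cL_s(X)=h(s),\qquad \partial_s\cL_s(X)=h'(s).
\end{equation}
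By \eqref{fg}, the mirror symmetry permutes the branches as it does the phases. It acts by $s\mapsto\theta-s$ for $s<\theta$, and by $s\mapsto\theta+\ga-s$ for $s>\theta$.

For $s>\delta$, the line $\cL_s=g(s)$ has slope $-A$ and meets the side $x=1$ at height $\kappa$ above $O_2$, where
$$A=\frac{\phi(s-\delta)+\psi(s-\theta)}{\phi(s)+\phi(s-\delta)},\qquad
\kappa=\frac{2\phi(s)-f(s)}{\phi(s)+\phi(s-\delta)} .$$
With $\xi=s-\theta$, these are the tangent lines found in \cite[Section 4]{DF}. Thus $\Gamma_0$, $\Gamma_2$ and $\Gamma_1$ are the NE, SE and NW branches predicted there. The inner branches are $\Gamma_3$, $\Gamma_4$ and $\Gamma_5$.

\begin{lemma}\label{geom}
\begin{enumerate}
\item[(a)] The system \eqref{env} has a unique solution, which extends analytically to the ends of the range of $s$. The branches $\Gamma_1,\Gamma_3,\Gamma_5,\Gamma_4,\Gamma_2,\Gamma_0$ join in this order into a closed curve $\Gamma$. The junction $J_{ij}$ of $\Gamma_i$ and $\Gamma_j$ is given by
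\begin{gather*}
J_{13}=\frac{f(\delta)}{\phi(\delta)+\phi(\theta-\delta)}\,(-1,1),\qquad
J_{35}=\Big(0,\frac{f(\theta)}{\phi(\theta)+\phi(\theta-\delta)}\Big),\\
J_{20}=\Big(1,\frac{2\phi(\theta)-f(\theta)}{\phi(\theta)+\phi(\theta-\delta)}-1\Big),
\end{gather*}
and $J_{24},J_{45},J_{10}$ are obtained by the mirror symmetry.
\item[(b)] If $j\in\{0,5\}$ and $X_j(s)$ has $y>0$, then $X_j(s)$ is also the unique solution of \eqref{env} with $\cL_s^+$ in place of $\cL_s$.
\item[(c)] For $P\in\cT$, the equation $\cL_s(P)=h(s)$ has finitely many solutions $s$. So has $\cL_s^+(P)=h(s)$ in $(\theta,\ga)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By symmetry assume $s>\delta$. Then $\nabla\cL_s=\sum_i\phi(u_i)\mathbf n_i$, where $u_1<u_2<u_3$ are the angles of the probe. The vectors $\mathbf n_i$ are $(1,1),(0,1),(-1,0)$ in Sweep 1 and $(1,0),(1,1),(0,1)$ in Sweep 2. In both cases $\det(\mathbf n_i,\mathbf n_k)=1$ for $i<k$. Strict convexity of $\log\phi$ gives
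\begin{equation}\label{wr}
\det(\nabla\cL_s,\partial_s\nabla\cL_s)=\sum_{i<k}\big(\phi(u_i)\phi'(u_k)-\phi'(u_i)\phi(u_k)\big)>0 .
\end{equation}
Near an end $s_0$ of the range, $(s-s_0)(\cL_s-h(s))$ is analytic in $s$. Its first two Taylor coefficients are affine functions with independent linear parts, and $X_j(s_0)$ is their common zero. Using $\psi(u)=1/u+O(1)$, one finds the stated points from both sides of $s_0=\delta$ and $s_0=\theta$. The remaining ends follow by symmetry.

(b) Write $\cL_s^+=d_0x+d_\pm y$ for $\pm y\geq0$. Eliminating $x$ from the system gives
$$(d_0d_\pm'-d_0'd_\pm)\,y=d_0h'-d_0'h.$$
Both coefficients of $y$ are positive, as in \eqref{wr}. So the sign of $y$ is that of the right side, as it is for $X_j(s)$.

(c) Since $0<f(\theta)=\chi(\ga-\theta)<\phi(\theta)$, each branch has two distinct ends. Hence $\cL_s(P)-h(s)$ does not vanish identically on any of the three ranges, and it is meromorphic near their closures. It remains to consider $\cL_s^+$ at a point with $y<0$, and therefore $x>0$. There $\cL_s^+(P)$ has a pole at $\theta$, unlike $f$, and no pole at $\ga$, unlike $g$.
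\end{proof}

\subsection{Moving the probe}

Fix one of the two sweeps, and sample a configuration with the probe in its initial position. Move the probe across the vertices of $\cG$, one at a time. After each move, sample the three inner arrows of the new triangle from their conditional law given the six outer ones. By the Yang--Baxter equation, the configuration has the Boltzmann law at every stage. In particular Theorem \ref{flips} applies at the end.

We follow two facets of the \emph{initial} configuration, as drawn in $\cG$.
\begin{itemize}
\item The \emph{outer facet} lies above the first path of $-$ edges, which is its bottom wall. It has no top wall.
\item The \emph{inner facet} lies between the two paths of $+$ edges that end on either side of the second group of outputs. These are its top and bottom walls. They start at adjacent inputs.
\end{itemize}
In Sweep 1 these facets are $\cC_2$ and $\cC_3$. In Sweep 2, Lemma \ref{reduced} allows us to assume that they coincide with $\cC_0$ and $\cC_5$ in the top $n$ rows. Up to one lattice step, they stay out of the prolonged part of the lattice.

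Fix one of the two facets, and encode signs by $0$ and $1$ so that its walls carry $1$. Let $\omega(e)$ be the initial value of an edge $e$. While the probe crosses $e$, the part of $e$ ahead of the probe carries $\omega(e)$, and the part behind it carries some value $\omega'(e)$. Let $q(D)$ be the value of the probe while it crosses a face $D$. The ice rule reads
\begin{equation}\label{ice}
\omega'(e)=\omega(e)+q(\text{face below }e)-q(\text{face above }e).
\end{equation}
The move at a vertex $V$ chooses $q(D)$ for the face $D$ to the right of $V$. This determines $\omega'$ on the two outgoing edges by \eqref{ice}. If both results lie in $\{0,1\}$, the ice rule at $V$ holds automatically. All weights are positive, so every such choice has probability at least some $p>0$ independent of $n$.

Give a face the label $0$ if it lies above the top wall, $1$ if it lies below the bottom wall, and $q(D)$ if it belongs to the facet. Inside the facet $\omega=0$, so by \eqref{ice} the labels are nondecreasing down the probe. The first label is $0$ and the last is $1$. Thus in every position the probe crosses exactly one edge that separates the two labels. These edges form a directed path, the \emph{interface}. It lies weakly between the walls and starts on the first edge of a wall. Up to a bounded number of lattice steps, it ends at $Y^{\rm out}_n$ for the outer facet and at $Y^{\rm in}_n$ for the inner one.

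For an edge $e$ of $\cG$ define
$$\Psi(e)=\prod_{\ell\text{ above }e}a(u_\ell)\prod_{\ell\text{ below }e}b(u_\ell),\qquad \Lambda(e)=\partial_s\log\Psi(e).$$
Counting lines, we find that for edges of the triangle, up to a constant independent of $e$,
\begin{equation}\label{Lam}
\Lambda(e)=\sum_{\ell\text{ below }e}\phi(u_\ell)+O(1)=n\,L_s(e)+O(1),\qquad
L_s=\begin{cases}-\cL_s&\text{in Sweep 1},\\ \cL_s^+&\text{in Sweep 2}.\end{cases}
\end{equation}

\begin{lemma}\label{local}
Suppose the interface enters $V$. Conditionally on $\omega$ and on the earlier moves:
\begin{enumerate}
\item[(a)] If $V$ is not on the bottom wall, the interface leaves by the lower edge with probability at least $p$. If $V$ is not on the top wall, it leaves by the upper edge with probability at least $p$.
\item[(b)] If $V$ is on neither wall, the increment of $\Lambda$ has mean zero.
\item[(c)] In all cases $\Lambda$ decreases if the interface leaves by the lower edge, and increases if it leaves by the upper edge.
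\end{enumerate}
\end{lemma}

\begin{proof}
Let $D_\uparrow$, $D_\downarrow$ and $D$ be the faces above, below and to the right of $V$. The first two have labels $0$ and $1$, and the interface leaves by the lower edge exactly when $D$ gets label $0$.

(a) If $V$ is not on the bottom wall, then $D_\downarrow$ is in the facet, $q(D_\downarrow)=1$, and $D$ is not below the bottom wall. If $D$ is above the top wall, its label is $0$. Otherwise $D$ is in the facet, and we check that $q(D)=0$ is allowed. By \eqref{ice} it gives $\omega'=1$ on the lower edge. On the upper edge it gives $\omega'=0$ if $D_\uparrow$ is in the facet, and $\omega'=1-q(D_\uparrow)$ if not. The second statement is checked in the same way with $q(D)=1$.

(b) Here $\omega=0$ around $V$, while $\omega'=1$ exactly on the incoming edge $e$ and the outgoing edge $e'$ of the interface. Let $u$ be the angle at $V$. Let $w(e,e')$ be $b(u)$ if $e$ and $e'$ lie on the same line, and $c$ otherwise. Up to a common factor, the triangle has weight $a(u)\Psi(e)$ before the move and $w(e,e')\Psi(e')$ after it. The Yang--Baxter equation says that
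\begin{equation}\label{harm}
\sum_{e'}\frac{w(e,e')\,\Psi(e')}{a(u)\,\Psi(e)}=1,
\end{equation}
and the two summands are the transition probabilities. Since $u$ does not depend on $s$, differentiating \eqref{harm} in $s$ proves (b).

(c) The derivative of \eqref{harm} shows that, at any vertex, $\Lambda(e)$ is a strict convex combination of the two outgoing values. Let $u_1$ and $u_2=u_1-u$ be the angles of the probe with the upper and lower outgoing edges. The upper value exceeds the lower one by $\cot u_2+\cot(\ga-u_1)=a(u)/(a(u_1)b(u_2))>0$.
\end{proof}

We process the vertices in increasing order of the time $t$. In unscaled coordinates, $t=-2x-y$ in Sweep 1 and $t=x-y$ in Sweep 2, so that $t$ increases along every line. Once all vertices with $t\leq k$ have been processed, let $I_k$, $T_k$ and $B_k$ be the values of $\Lambda$ where the probe crosses the interface, the top wall and the bottom wall. There are $O(n)$ relevant integers $k$, and a path visits a bounded number of vertices in each step. So for some constant $C$ the three sequences have increments at most $C$ in absolute value, and $B_k-C\leq I_k\leq T_k+C$.

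For some weights a wall attracts the interface. The next lemma shows that it cannot drag the interface over a macroscopic distance. It takes the place of the monotonicity used in \cite{Agg,LZ}.

\begin{lemma}\label{nodrag}
Fix $\eps>0$. Uniformly in $k_0<k_1$, the following event has probability tending to $0$: the interface visits no vertex of the bottom wall between times $k_0$ and $k_1$, and $I_{k_1}>I_{k_0}+\eps n$. The same holds for the top wall and the inequality $I_{k_1}<I_{k_0}-\eps n$.
\end{lemma}

\begin{proof}
We prove the first statement, the second being symmetric. Condition on $\omega$, so that the walls are deterministic. Let $M_k$ be the sum, up to time $k$, of the increments of $\Lambda$ along the interface at vertices on neither wall. By Lemma \ref{local}(b) this is a martingale with bounded increments. By Azuma's inequality, with probability tending to $1$,
\begin{equation}\label{azuma}
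|M_j-M_k|\leq n^{2/3}\quad\text{for all }j,k.
\end{equation}
This settles the case in which the interface meets neither wall. If it meets the top wall only, then $T\leq I_{k_0}+O(n^{2/3})$ at the first meeting. It is therefore enough to show that, with probability tending to $1$, either the bottom wall is met or
\begin{equation}\label{goal}
I_{k_1}\leq\min_{[k_0,k_1]}T+\eps n/2 .
\end{equation}

Choose $\beta>0$, independent of $n,k_0,k_1$, with $\beta(k_1-k_0)\leq\eps n/4$. Call $k\in[k_0,k_1]$ \emph{good} if $T_j\geq T_k+\beta(j-k)$ for all $j\in[k,k_1]$. The first good time minimizes $T_k-\beta k$, and this quantity grows by at most $C$ from one good time to the next. So each of the first $n^{7/8}$ good times $k$ satisfies
\begin{equation}\label{good}
T_k\leq\min_{[k_0,k_1]}T+\eps n/4+Cn^{7/8}.
\end{equation}
The time $k_1$ is good. If it is one of these times, \eqref{goal} follows. Otherwise we can select at least $n^{1/8}/2$ of them such that the intervals $[k,k+n^{3/4}]$ are disjoint and lie in $[k_0,k_1]$.

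Let $K$ be a large constant. Call a selected time $k$ a \emph{success} if the interface avoids the top wall during $[k+K,k+n^{3/4}]$, or meets the bottom wall during $[k,k+n^{3/4}]$. We bound the probability of success from below, given the past at time $k$. By Lemma \ref{local}(a), with probability at least $p^{CK}$ the interface meets the bottom wall or takes only lower edges during the next $K$ steps. In the latter case $I_{k+K}\leq T_k+C$, by Lemma \ref{local}(c). If $K$ is large, Azuma's inequality and a union bound show that, with conditional probability at least $\frac12$,
$$M_j-M_{k+K}\leq\beta(j-k)/2\quad\text{for all }j\geq k+K.$$
Since $k$ is good, $T_j-I_j$ then stays above $\beta K/2-C$, which prevents a meeting with the top wall. So each selected time is a success with conditional probability at least $p^{CK}/2$. With probability tending to $1$, some selected time $k$ is a success.

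Assume this, together with \eqref{azuma}, and suppose the bottom wall is not met. After time $k+n^{3/4}$ the top wall stays above $T_k+\beta n^{3/4}$. Until its next meeting with that wall, the interface stays below $T_k+O(n^{2/3})$. Hence there is no further meeting up to time $k_1$, and $I_{k_1}\leq T_k+O(n^{2/3})$. With \eqref{good} this proves \eqref{goal}.
\end{proof}

\subsection{Tangent lines}

As functions of $\tau=k/n$, the rescaled positions of the walls and of the interface are uniformly Lipschitz. They are constant before the probe reaches the path and after it has passed it. Run the sweep from the same $\omega$ for each $s$ in a countable dense set $\mathcal S$. Along any sequence of sizes there is a subsequence along which all these curves converge jointly in law. By Skorokhod's representation theorem we may assume that they converge almost surely. The facets then converge too.

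Let $I_s(\tau)$, $T_s(\tau)$ and $B_s(\tau)$ be the values of $L_s$ along the limit curves, and let $\tau_1$ be the final time. In this subsection $h$ denotes $g$ for the outer facet and $f$ for the inner one, multiplied by $-1$ in Sweep 1 as in \eqref{Lam}. Theorem \ref{flips} and Lemma \ref{nodrag}, applied at rational times, show that almost surely, for all $s\in\mathcal S$:
\begin{equation}\label{sk}
\begin{gathered}
B_s\leq I_s\leq T_s,\qquad I_s(\tau_1)=h(s),\\
I_s\text{ is nonincreasing on every interval where }I_s>B_s,\\
I_s\text{ is nondecreasing on every interval where }I_s<T_s.
\end{gathered}
\end{equation}
For the outer facet, $T_s=+\infty$ and initially $I_s=B_s$. For the inner facet, initially $B_s=I_s=T_s$.

\begin{prop}\label{tangent}
Almost surely, for all but finitely many $s\in\mathcal S$, a limit wall contains a point $X$ with
$$L_s(X)=h(s),\qquad\partial_sL_s(X)=h'(s).$$
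For the inner facet, the part of the level line $L_s=h(s)$ between $X$ and $\lim Y_n^{\rm in}$ lies in the limit facet.
\end{prop}

\begin{proof}
For the outer facet, \eqref{sk} says that $I_s$ is the running maximum of $B_s$. Thus $h(s)$ is the maximum of $L_s$ on the wall, for all $s$ by continuity. Let $X$ be a point where the maximum is attained. Then $s'\mapsto L_{s'}(X)-h(s')$ is nonpositive and vanishes at $s$, so its derivative vanishes there.

For the inner facet, first note that two of the three limit curves are at the same point whenever they have the same value of $L_s$ at the same time. Indeed, by \eqref{Lam} the probe crosses $o(n)$ edges between them, and the faces of the facet have bounded diameter.

Let $P$ be the position of the two walls at the last time they coincide. Discard those $s$ for which the level line $L_s=h(s)$ contains $P$ or the final point of a wall. By Lemma \ref{geom}(c) there are finitely many of them. For the remaining $s$ we have $B_s(\tau_1)<h(s)<T_s(\tau_1)$.

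For any $s\in\mathcal S$, let $\tau_B(s)$ be the last time at which $B_s\geq h(s)$, and $\tau_T(s)$ the last time at which $T_s\leq h(s)$. These times exist, and
\begin{equation}\label{sep}
T_s\geq h(s)\ \text{ on }[\tau_B(s),\tau_1],\qquad B_s\leq h(s)\ \text{ on }[\tau_T(s),\tau_1].
\end{equation}
To see this, let $\tau_0$ be the last time at which $I_s=B_s$. On $[\tau_0,\tau_1]$ the function $I_s$ is nonincreasing, so $T_s\geq I_s\geq h(s)$ there. In particular $B_s(\tau_0)\geq h(s)$, so $\tau_0\leq\tau_B(s)$. The second inequality is symmetric.

Now let $s$ be a value that was not discarded. If $\tau_B(s)=\tau_T(s)$, then at that time the walls coincide on the level line, and afterwards $B_s<h(s)<T_s$. The level line would then contain $P$, which was excluded. Suppose that $\tau_T(s)>\tau_B(s)$, the other case being symmetric. Let $X$ be the position of the top wall at time $\tau_T(s)$, so that $L_s(X)=h(s)$.

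On the compact interval $[\tau_T(s),\tau_1]$ we have $B_s<h(s)$. The same inequality holds there for all $s'$ near $s$. For such $s'\in\mathcal S$ we get $\tau_B(s')<\tau_T(s)$, and \eqref{sep} gives $L_{s'}(X)\geq h(s')$. Equality holds at $s'=s$, so the derivatives agree at $s$.

Finally, after time $\tau_T(s)$ we have $B_s<h(s)<T_s$. The function $I_s$ ends at $h(s)$, and it is locally constant while strictly between $B_s$ and $T_s$. So it equals $h(s)$ on $[\tau_T(s),\tau_1]$. During this period the limit interface runs along the level line from $X$ to $\lim Y_n^{\rm in}$, inside the limit facet.
\end{proof}

\subsection{Frozen domains}

Close the branch $\Gamma_j$ into a loop by joining both of its ends to $O_j$ with straight segments. Let $\Phi_j$ be the region enclosed, meaning the open set of points around which this loop has nonzero winding number.

\begin{thm}\label{main}
Consider the 20V$_3$ model on $\cT_m$ with any weights \eqref{range}, and let $\Gamma_0,\dots,\Gamma_5$ be the branches \eqref{branches}. Fix $j\in\{0,\dots,5\}$, a compact set $\mathcal K\subset\Phi_j$ and $\eps>0$. With probability tending to $1$ as $m\to\infty$:
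\begin{enumerate}
\item[(a)] The set $\mathcal K$ lies inside the facet $\cC_j$, and all its vertices are frozen in the phase $F_j$.
\item[(b)] Every point of $\Gamma_j$ lies within $\eps$ of a wall of $\cC_j$, and hence of an edge that violates $F_j$.
\end{enumerate}
Moreover, every interior point of $\cT$ in the unbounded component of $\R^2\setminus\Gamma$ lies in exactly one of the regions $\Phi_j$, or on one of the segments $[O,J_{35}]$ and $[O,J_{45}]$.
\end{thm}

\begin{proof}
We show that in every subsequential limit, almost surely, $\Gamma_j$ lies on the limit walls of $\cC_j$ and the whole $j$-th loop lies in the limit facet. The first property gives (b). The second gives (a). Indeed, the limit facet is the closed region between two graphs, so a loop inside it can wind only around its own points. The open set $\Phi_j$ thus lies strictly between the two graphs, and these are uniform limits of the graphs bounding $\cC_j$.

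\emph{The branches $\Gamma_1,\dots,\Gamma_4$.} Proposition \ref{tangent} for Sweep 1 places a dense subset of $\Gamma_2$ on the limit wall of $\cC_2$, and a dense subset of $\Gamma_3$ on the limit walls of $\cC_3$. The walls are closed, so they contain these branches. The mirror symmetry gives the same for $\Gamma_1$ and $\Gamma_4$.

\emph{The branches $\Gamma_0$ and $\Gamma_5$.} Let $j\in\{0,5\}$. By Proposition \ref{tangent} for Sweep 2 and Lemma \ref{geom}(b), the part of $\Gamma_j$ in $y>0$ lies on the limit walls of the reduced model. By Lemma \ref{reduced} it lies on those of $\cC_j$. By the mirror symmetry, so does the part of $\Gamma_j$ in $x>0$. For $\theta<s<\ga$ we have $\cL_s\leq0$ on the quadrant $x,y\leq0$, while $f(s)$ and $g(s)$ are positive. So every point $X_j(s)$ belongs to one of these two parts.

\emph{The straight segments.} The junctions lie on limit walls, so they belong to $\cT$. By Lemma \ref{geom}(a) and the positivity of $f$, the points $J_{10},J_{20},J_{24},J_{13}$ lie along the blocks N, E, S, W respectively. The segments of the loops that lie on $\partial\cT$ therefore belong to the corresponding limit facets, by Section \ref{trisec}.

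It remains to treat $[O,J_{35}]$, since $[O,J_{45}]$ is its mirror image. By Proposition \ref{tangent}, for a dense set of $s$ the limit of $\cC_3$ contains the tangent segment from $X_3(s)$ to the hypotenuse. As $s\uparrow\theta$ this segment tends to $[O,J_{35}]$. For $s$ slightly larger than $\theta$, the point $X_5(s)$ has $y>0$. For a dense set of such $s$, the limit of $\cC_5$ contains the tangent segment from $X_5(s)$ to the axis $y=0$. As $s\downarrow\theta$ this segment also tends to $[O,J_{35}]$. This completes the proof of (a) and (b).

For the last statement, orient the six loops like $\Gamma$ and add them. The two inner segments cancel, and what remains is $\Gamma$ together with one turn around $\partial\cT$. Take an interior point of $\cT$ outside $\Gamma$ and off the two segments. The six winding numbers at this point add up to $\pm1$, so the point lies in some $\Phi_j$. The regions $\Phi_j$ are disjoint by (a).
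\end{proof}

\subsection{The 6V model}

Any positive 6V weights with $-1<\Delta<1$ are proportional to $(a(\theta),b(\theta),c)$ for some $0<\theta<\ga<\pi$, with $\Delta=-\cos\ga$. Rescale the $n\times n$ square with DWBC to $[0,1]^2$. The $+$ edges form $n$ paths from the left side to the bottom side. The highest of them bounds the frozen NE corner.

\begin{thm}\label{sixv}
For all positive weights with $-1<\Delta<1$, the highest path of the 6V-DWBC model converges in probability, in the Hausdorff distance. Its limit is the Colomo--Pronko arc, that is, the envelope of the lines
$$(1-x)\,\phi(s-\theta)+(1-y)\,\phi(s)=f(s),\qquad\theta<s<\ga,$$
continued along the top and right sides to $(0,1)$ and $(1,0)$.
\end{thm}

\begin{proof}
Perform Sweep 2 with no spectators, so that nothing is prolonged and the third group of outputs is empty. The factor $a(\si-\delta)^m$ disappears from \eqref{cut}, and \eqref{Lam} holds with $L_s=x\,\phi(s-\theta)+y\,\phi(s)$. With $Y_n^{\rm out}=(1,y)$, the limit \eqref{lln} reads $y\,\phi(s)\to\phi(s)-f(s)$. This says that $L_s(Y_n^{\rm out})\to g(s)$.

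Lemmas \ref{local} and \ref{nodrag} and the outer case of Proposition \ref{tangent} apply without change. So every subsequential limit of the highest path contains the envelope of the lines $L_s=g(s)$, which are the stated lines. As in Lemma \ref{geom}(a), this envelope is a continuous curve from $(1,z)$ to $(z,1)$, where $z=1-f(\theta)/\phi(\theta)\in(0,1)$. There is only one monotone path from $(0,1)$ to $(1,0)$ containing such a curve.
\end{proof}

The other three corners follow by the reflections of the square in its horizontal and vertical axes, each of which exchanges $a$ and $b$.

\section{Examples}\label{exsec}

\subsection{Example I: uniform weights}

The uniform measure corresponds to $\ga=\frac{3\pi}4$, $\theta=\frac\pi2$ and $\delta=\frac\pi4$. Put $v=2s-\frac\pi2$ and
$$H(v)=\frac2{\sqrt3}\sin\frac{2v}3-\frac12 .$$
The tangent lines \eqref{branches} simplify to
\begin{align*}
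\Gamma_3:&\quad(x+y-\tfrac12)\cos v-(x-\tfrac12)\sin v=H(v),&&0\leq v\leq\tfrac\pi2,\\
\Gamma_5:&\quad(y-\tfrac12)\cos v-(x-\tfrac12)\sin v=H(v),&&\tfrac\pi2\leq v\leq\pi,\\
\Gamma_0:&\quad(y+\tfrac12)\cos v-(x+\tfrac12)\sin v=H(-v),&&\tfrac\pi2\leq v\leq\pi.
\end{align*}
It was observed in \cite{DF} that $\Gamma_0$ lies on an algebraic curve of degree $10$. Replacing $v$ by $-v$ shows that $\Gamma_5$ lies on the image of that curve under $(x,y)\mapsto(-x,y+1)$. The branches $\Gamma_3$ and $\Gamma_4$ lie on shears of this image. The two segments separating frozen phases have length $\frac12-\frac2{3\sqrt3}\approx0.1151$.

The branch $\Gamma_3$ has a cusp where $H+H''=0$, that is, where $\sin\frac{2v}3=\frac{9\sqrt3}{20}$. The cusp is near $(0.0005,0.1212)$, and so differs from the junction $J_{35}$. The branch crosses the line $x=0$, turns back at the cusp, and then touches that line at $J_{35}$. Proposition \ref{tangent} covers this without knowing the position of the cusp, because it allows the tangency point to lie on either wall.

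\subsection{Example II: free fermions}

For $\ga=\frac\pi2$ we have $\psi(u)=2/\sin2u$ and $f(s)=\cot s+\tan(s-\theta)$. Hence $\cL_{s+\pi/2}=-\cL_s$ and $g(s)=-f(s+\frac\pi2)$. All six branches belong to the envelope of the single family
$$\frac{2y}{\sin2s}+\frac{2(x+y)}{\sin2(s-\delta)}+\frac{2x}{\sin2(s-\theta)}=\cot s+\tan(s-\theta),\qquad s\in\R/\pi\Z .$$
Theorem \ref{main} thus justifies the analytic continuation used in \cite{DF} to draw the inner branches in this case.

\section{Discussion}\label{discsec}

We have determined the six frozen domains of the 20V$_3$ model and their boundaries throughout the disordered phase, and likewise the frozen corners of the 6V-DWBC model. The only exact inputs were the Yang--Baxter equation and Izergin's determinant.

Our results do not describe the configuration inside $\Gamma$. In particular the limit shape there remains to be found. Nor do they give fluctuations. One expects the Airy behavior proved in \cite{LZ} to persist along the smooth parts of $\Gamma$, and proving this by our method would require a much sharper form of Lemma \ref{nodrag}.

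Finally, Lemmas \ref{unravel}, \ref{local} and \ref{nodrag} use very little of the geometry of the triangle. It would be natural to apply them to the square 20V domains of \cite{DDG}, and to look for a version with a reflecting boundary.

\end{document}
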